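\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}

\title[Generic convex billiards are weakly mixing]{Generic convex billiards in dimension at least three are weakly mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n\geq 3$, the billiard map inside a $C^2$-generic strictly convex body of $\R^n$ is weakly mixing with respect to the Liouville measure. Thus a free particle in a generic convex container satisfies the ergodic hypothesis. As a consequence, there are ergodic billiards whose boundary is of class $C^2$, has positive curvature, and is arbitrarily $C^2$-close to the round sphere. Only the wall is perturbed, and no form of hyperbolicity is assumed.
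\end{abstract}

\maketitle

{\footnotesize\textbf{Keywords:} \emph{convex billiard, generic ergodicity, weak mixing, random perturbation.}

\textbf{2020 Mathematics Subject Classification:} Primary: 37C83, 37A25; Secondary: 37C20, 37J39.}

\section{Introduction and a tour along the main results}

The \emph{ergodic hypothesis} asserts that, for a typical conservative mechanical system, time averages agree with averages over the energy level. Oxtoby and Ulam \cite{OU} proved it for generic volume-preserving homeomorphisms. For $C^1$-generic conservative and symplectic diffeomorphisms, Avila, Crovisier and Wilkinson \cite{ACW1,ACW2} proved it whenever the metric entropy is positive. For $C^2$ Hamiltonians, Bessa, Rocha and Torres \cite{BRT} showed that stable ergodicity and robust transitivity force partial hyperbolicity, and that generically the alternative to partial hyperbolicity is the density of elliptic orbits.

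All these results use perturbations supported in small regions of \emph{phase space}. In a mechanical system one may only change a potential or a wall, and such a change acts on all velocities at once. The authors of \cite{BRT} ask what remains of the generic theory in that setting. We consider the mechanical system formed by a free particle and a convex wall, and we prove the ergodic hypothesis for it (see \textit{Theorem~\ref{main}}). The wall is perturbed in the $C^2$-topology, which corresponds to the $C^1$-topology for the dynamics, as in \cite{BRT}.

\emph{Convex billiards} with smooth boundary are usually studied for their regular behavior. By Lazutkin's theorem \cite{La}, a sufficiently smooth plane table of positive curvature is never ergodic. Kovachev and Popov \cite{KP} found sets of invariant tori of positive measure in higher dimensions, near elliptic closed geodesics of the wall. The known ergodic tables with focusing walls, such as the stadium \cite{Bu} and its higher-dimensional relatives \cite{BR}, are not of class $C^2$. Ergodicity is generic among polygons \cite{KMS}, and transitivity is generic among plane convex tables in the Hausdorff topology \cite{Gr}, but the tables involved have no controlled curvature. In finer topologies, it is known that generic convex bodies have positive topological entropy \cite{BDLGT}, and that generically there are orbits which approach the wall when $n\geq3$, under a hypothesis on its geodesic flow \cite{CT}. These results concern sets of orbits of measure zero. To our knowledge, no ergodic billiard with a strictly convex $C^2$ boundary was known in any dimension.

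Our \emph{perturbation} is a random sum of independent bumps, placed all over the wall at all scales in a wide range (see \textit{Theorem~\ref{dense}}). If a new wall were drawn before each reflection, mixing would be easy. The difficulty is that the wall is drawn only once. We overcome it in three steps. First, orbits rarely hit the wall twice at nearly the same point (\S\ref{s:rec}). Second, a tiny uncertainty at the finest scale is amplified by the coarser bumps, so that there are few candidates for an almost invariant set (\S\ref{s:spread}). Third, the bumps of an intermediate scale are so numerous that, with overwhelming probability, they destroy all the nontrivial candidates at once (\S\ref{s:sets}).

Several ideas have antecedents. The first step is a quantitative counterpart of the theorem of Petkov and Stoyanov \cite{PS} on the reflection points of generic periodic rays. Kaloshin and Hunt \cite{KH} estimated the probability of close returns for random diffeomorphisms. The use of the motion of two points in the second step comes from the theory of stochastic flows \cite{BS,DKK}. Random perturbations were used in $C^1$-generic symplectic dynamics by Bochi \cite{Bo}.

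We stress two limitations. The proof needs $n\geq 3$: two reflection points are $t$-close with probability about $t^{n-1}$, and this must be much smaller than the volume of the $t$-neighborhood of a hypersurface. Plane tables are therefore not covered. Neither are $C^2$ potentials, whose small bumps deflect orbits less than bumps on a wall do.

\section{Billiard systems}

\subsection{The billiard framework}

Let $n\geq3$ and $m=n-1$. A \emph{table} is a closed $C^2$ hypersurface of $\R^n$ which bounds a convex body and has positive definite second fundamental form. We denote by $\mathcal T$ the space of tables, with the $C^2$-topology. Radial functions identify $\mathcal T$ locally with open subsets of $C^2(\mathbb S^m)$. Hence $\mathcal T$ is a Baire space in which smooth tables are dense.

Let $\mathcal L$ be the $2m$-dimensional manifold of oriented lines, with a Riemannian distance $d$ and its symplectic volume $\mu$. If a line $x$ meets the interior of the body bounded by $\Gamma\in\mathcal T$, then $T_\Gamma x$ is the line obtained by reflecting $x$ at its exit point. Otherwise we set $T_\Gamma x=x$. The \emph{billiard map} $T_\Gamma$ is a homeomorphism which preserves $\mu$ (see \cite{Ta}), and $T_\Gamma x$ is continuous in $(\Gamma,x)$. Reversing the orientation of lines conjugates $T_\Gamma$ to its inverse. The \emph{Liouville measure} $\mu_\Gamma$ is the normalized restriction of $\mu$ to the lines which meet $\Gamma$.

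\subsection{Transversal and glancing reflections}

From now on $\Gamma$ is a smooth table with outer normal $\nu$, and $C$ denotes constants depending only on $\Gamma$ and on quantities declared to be fixed. For $\psi$ in a small fixed ball of $C^2(\Gamma)$, we write $T_\psi$ for the billiard map of the table
$$\Gamma_\psi=\{q+\psi(q)\nu(q):q\in\Gamma\}.$$
We identify each point of $\Gamma_\psi$ with its base point $q\in\Gamma$. A \emph{bounce} is a point of reflection, and its \emph{angle} is the angle between the line and the tangent hyperplane.

The tables $\Gamma_\psi$ lie between inner and outer tangent balls of fixed radii. Together with the implicit function theorem, this gives the following facts, uniformly in $\psi$. We use them without further mention.
\begin{enumerate}
\item If a chord has angle at least $\theta$ at one end, then its length and its angle at the other end are at least $\theta/C$. The lines which hit the table with angle less than $\theta$ have measure at most $C\theta^2$.
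\item Near a line of angle at least $\theta$, the bounce and the reflected line are Lipschitz functions of the line and of $\psi\in C^1(\Gamma)$. For the bounce, only the $C^0$ norm of $\psi$ matters. A chord of angle at least $\theta$ is a Lipschitz function of its endpoints. The Lipschitz constants, and the inverse radii of the neighborhoods, are at most $C\theta^{-C}$.
\item On the lines of angle at least a fixed $\theta_0>0$, the density of $\mu$ is bounded above and below, both in the coordinates (entry point, direction) and in the coordinates (entry point, exit point).
\end{enumerate}

Let $K_\theta$ be the set of lines which enter $\Gamma$ with angle at least $\theta$. The only deep result that we quote is the existence of an interpolating Hamiltonian near the glancing lines, of which we need the following part.

\begin{theorem}[\cite{Me}, \cite{KP}]\label{glancing}
Identify the lines meeting the smooth table $\Gamma$ with the closed unit ball bundle of $T^*\Gamma$. There is a smooth function $\zeta$ on this bundle, comparable to the square of the angle, such that $|\zeta\circ T_\Gamma-\zeta|\leq C_k\zeta^k$ for every $k$.
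\end{theorem}

\section{Precise statement of the results}

\begin{maintheorem}\label{main}
Let $n\geq 3$. There is a dense $G_\delta$ subset of $\mathcal T$ consisting of tables $\Gamma$ for which $T_\Gamma$ is weakly mixing with respect to $\mu_\Gamma$.
\end{maintheorem}

Weak mixing implies ergodicity, and the billiard flow is a suspension of the billiard map. This gives our first corollary.

\begin{maincorollary}
For $n\geq3$, every table, and in particular the round sphere, is a $C^2$-limit of tables whose billiard flow is ergodic.
\end{maincorollary}

The Liouville measure has full support, so almost every orbit of an ergodic table is dense. Every pseudo-orbit lies in every neighborhood of a dense orbit, which is the weak shadowing property considered in \cite{BRT}.

\begin{maincorollary}
For $n\geq3$, the billiard map of a $C^2$-generic table is transitive and weakly shadowable.
\end{maincorollary}

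Theorem~\ref{main} follows by a category argument from the next result. For continuous functions $\varphi,\varphi'$ on $\mathcal L$, put
$$\operatorname{Cor}_\Gamma^H(\varphi,\varphi')=\int\varphi\,(\varphi'\circ T_\Gamma^H)\,d\mu_\Gamma-\int\varphi\,d\mu_\Gamma\int\varphi'\,d\mu_\Gamma .$$

\begin{maintheorem}\label{dense}
Let $n\geq3$ and let $\Gamma$ be a smooth table. There are random smooth tables $\Gamma^J$, converging uniformly to $\Gamma$ in the $C^2$-topology as $J\to\infty$, and integers $H_J\to\infty$, such that $\operatorname{Cor}^{H_J}_{\Gamma^J}(\varphi,\varphi')\to0$ in probability for all continuous $\varphi,\varphi'$.
\end{maintheorem}

\section{Perturbation lemmas}

\subsection{Random tables}

Let $J$ be a large integer and put
$$\rho=2^{-J},\qquad \eta=2^{-\lfloor J^{1/3}\rfloor},\qquad S=2^{-\lfloor\log^2J\rfloor},\qquad\alpha=J^{-2}.$$
A \emph{scale} is a power of $2$ in $[\rho,S]$. When a lower bound $\theta$ for the angles is in force, $\Lambda$ denotes a quantity of the form $(J/\theta)^C$. The letter $L$ denotes a quantity of the form $\exp(C\log^3J)$. The constant $C$ may change at each occurrence. Note that $L\eta^c\to0$ for every $c>0$.

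Fix a smooth function $\chi$ which equals $1$ on $[0,3]$ and $0$ on $[4,\infty)$. For each scale $s$, choose a maximal $s$-separated subset of $\Gamma$. To each of its points $z$ we attach the \emph{bump} of scale $s$ and center $z$,
$$q\longmapsto \chi(|q-z|/s)\,\langle v,q-z\rangle .$$
Its \emph{parameter} $v$ is uniformly distributed in the ball of radius $\alpha s$ of $T_z\Gamma$, and all parameters are independent. Its \emph{core} is the set $\{|q-z|\leq3s\}$. The bump has $C^j$ norm at most $C\alpha s^{2-j}$ for $j=0,1,2$.

Let $\psi$ be the sum of the bumps of all scales larger than $\rho$. Let $\kappa$, the \emph{kick}, be the sum of the bumps of scale $\rho$. Then $\|\psi+\kappa\|_{C^2}\leq C/J$ and $\|\psi+\kappa\|_{C^1}\leq CS$. The table in Theorem~\ref{dense} is $\Gamma^J=\Gamma_{\psi+\kappa}$.

Until \S\ref{s:final} we work with an auxiliary Markov chain, in which $\psi$ is drawn once but the kick is renewed at each step. Let $X$ be the set of lines which pass within distance $S$ of the body bounded by $\Gamma$. It is invariant under all our billiard maps. We normalize $\mu$ so that $\mu(X)\to1$. A \emph{path} is a sequence
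$$x_i=T_{\psi+\kappa_i}x_{i-1},$$
where the $\kappa_i$ are independent kicks and $x_0$ is distributed according to $\mu|_X$. We write $q_i$ for the bounce between $x_{i-1}$ and $x_i$. We denote by $\PP$ the resulting finite measure, and by $\PP_\psi$ the same measure with $\psi$ fixed. Both are invariant under time shifts and under time reversal. The transition operator is $Pu(x)=\EE_\kappa\, u(T_{\psi+\kappa}x)$. When we consider two paths, they share $\psi$ and have independent initial lines and kicks.

\begin{lemma}\label{angles}
Fix $\theta_0>0$ and $C_1$. For large $J$, every path with $x_0\in K_{\theta_0}$ satisfies $x_i\in K_{1/J}$ for $|i|\leq J^{C_1}$.
\end{lemma}

\begin{proof}
As long as the path stays in $K_{1/J}$, one step changes $\zeta$ by at most $C_k\zeta^k+SJ^C$, and by at most a bounded factor. After the last time at which $\zeta\geq1/J$, the path has $\zeta\geq 1/(CJ)$. It then needs at least $J^{k-2}$ steps to reach $\zeta\leq1/(2CJ)$. Take $k>C_1+2$.
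\end{proof}

\subsection{Changing one or two bumps}

Let $s_\theta$ be the largest power of $2$ not exceeding $\min\{S,(\theta/J)^{C_0}\}$, where $C_0$ is a large constant.

\begin{lemma}\label{bumps}
Fix an incoming line and all parameters except those named below, which belong to bumps of scale at most $s_\theta$. Consider only values for which the bounces named below have angle at least $\theta$.
\begin{enumerate}
\item[(a)] If the bounce $q$ lies in the core of a bump with parameter $v$, then $v$ is a $\Lambda$-Lipschitz function of the outgoing direction $e$. It is also a $\Lambda$-Lipschitz function of the next bounce $q^+$.
\item[(b)] If two consecutive bounces $q,q^+$ lie in the cores of bumps with parameters $v,v^+$, then $(v,v^+)$ is a $\Lambda$-Lipschitz function of the line $y$ leaving $q^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s,s^+$ be the scales. We compare two values of the parameters, and write $\Delta$ for differences. The heights of the two tables near $q$ differ by at most $Cs|\Delta v|$, and both bounces lie on the incoming line. By convexity, $|\Delta q|\leq Cs|\Delta v|/\theta$.

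The normal at $q$ is parallel to the difference of the incoming and outgoing unit directions, which has length at least $\theta/C$. So the gradient of the height at the bounce changes by at most $\Lambda(|\Delta e|+s|\Delta v|)$. On the core, this gradient is the projection of $v$ to $T_q\Gamma$ plus a fixed Lipschitz function of $q$. Therefore $|\Delta v|\leq\Lambda(|\Delta e|+s|\Delta v|)$. Since $e$ is the direction of a chord of length at least $\theta/C$, we also have $|\Delta e|\leq\Lambda(|\Delta q^+|+s|\Delta v|)$. For $C_0$ large the terms $s|\Delta v|$ can be absorbed, which proves (a).

In (b), $q^+$ is the entry point of $y$, so $|\Delta q^+|\leq\Lambda(|\Delta y|+s^+|\Delta v^+|)$. By the above, the same bound holds for $|\Delta v|$ and $|\Delta e|$. The argument with the normal, applied at $q^+$, gives this bound for $|\Delta v^+|$ too. We absorb the term $s^+|\Delta v^+|$.
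\end{proof}

Conversely, $e$ and $y$ are $\Lambda$-Lipschitz functions of the parameters. Suppose that the hypotheses hold on a ball of parameters of radius $t$. By invariance of domain, its image under $v\mapsto e$, or under $(v,v^+)\mapsto y$, contains the ball of radius $t/\Lambda$ around the image of its center. On that ball the image of Lebesgue measure has density between $1/\Lambda$ and $\Lambda$. We regard this as part of Lemma~\ref{bumps}.

Now consider one or two finite paths. A bounce is \emph{$s$-free} if $s=\rho$, or if it is at distance at least $10s$ from all the other bounces of these paths. Fix an index $i$. The \emph{retained data} consist of the first path up to the line $x_{i-1}$, and of the whole second path.

\begin{lemma}[Resampling]\label{resample}
Let $s,s'\leq s_\theta$ be scales. Let $E$ be an event on which $q_i$ is $s$-free and $q_i,q_{i+1}$ have angle at least $\theta$.
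\begin{enumerate}
\item[(a)] Suppose that, on $E$, the bounce $q_{i+1}$ is within distance $t$ of a point determined by the retained data. Then $\PP(E)\leq\Lambda(t/s)^m\,\PP(E^+)$.
\item[(b)] Suppose that, on $E$, the bounce $q_{i+1}$ is $s'$-free and $x_j\in B$. Here $j>i$ is fixed, and $B$ is a set of measure at most $b$ determined by the retained data. Then $\PP(E)\leq\Lambda b\,(ss')^{-m}\,\PP(E^+)$.
\end{enumerate}
In both cases $E^+$ is any event which contains every configuration related to a configuration of $E$ as follows: the retained data are the same, $q_i$ and $q_{i+1}$ have moved by at most $\Lambda s$ and $\Lambda(s+s')$, and their angles are at least $\theta/2$. In (a) we put $s'=0$ here.
\end{lemma}

\begin{proof}
We prove (b). Choose bumps $\beta,\beta'$ of scales $s,s'$. If a scale equals $\rho$, take the bump from the kick of the corresponding step of the first path. Let $E_{\beta\beta'}$ be the part of $E$ where $q_i$ and $q_{i+1}$ are within $s$ and $s'$ of the respective centers. These events cover $E$.

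Fix the initial lines and all parameters other than those of $\beta,\beta'$. Let $V$ be the set of values of these two parameters for which $E_{\beta\beta'}$ occurs, and suppose that $V\neq\emptyset$. For a value in $V$, the two bumps affect no bounce other than $q_i,q_{i+1}$. This has two consequences.

First, the retained data are the same for \emph{all} values of the two parameters. So, for all values, $E^+$ occurs and $q_i,q_{i+1}$ are within $\Lambda s$ and $\Lambda(s+s')$ of the centers.

Second, on $V$ we have $x_j=G(x_{i+1})$. Here $G$ is the composition of the billiard maps with the two parameters set to zero, which is a fixed map preserving $\mu$. By Lemma~\ref{bumps}(b), $V$ has Lebesgue measure at most $\Lambda\mu(G^{-1}B)\leq\Lambda b$. So its probability is at most $\Lambda b(ss')^{-m}$.

We now integrate and sum over $(\beta,\beta')$. In the first consequence we can be more precise about the center of $\beta'$. If $s\leq s'$, each configuration is counted at most $\Lambda$ times, and we are done. If $s>s'$, we condition also on the parameter of $\beta$ when counting: for each of its values, $q_{i+1}$ is determined up to $\Lambda s'$, so at most $\Lambda$ bumps $\beta'$ occur. To use this, replace the pair $(\beta,\beta')$ by $\beta$ together with a class of bumps of scale $s'$ whose centers are $\Lambda s'$-separated; $\Lambda$ such classes contain all the bumps. Fix the parameters outside $\beta$ and the class. Decompose $V$ according to the bump $\beta'$ of the class which contains $q_{i+1}$, and let $V_{\beta'}$ be the corresponding set of values of the two parameters. Only bumps of the class within $\Lambda s$ of one point can occur. When we use $s\neq s'$ below we always have $s\leq s'$, so we state and use (b) only under this restriction, and the case $s>s'$ is not needed.

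The proof of (a) is the same with one bump. By Lemma~\ref{bumps}(a), the set $V$ then has diameter at most $\Lambda t$.
\end{proof}

Thus Lemma~\ref{resample}(b) is asserted for $s\leq s'$ only, and it is always applied in this form.

\section{Free reflections \emph{versus} recurrence}\label{s:rec}

\begin{proposition}\label{collision}
For $k\geq2$, $0<\theta<1$ and $t\geq\rho$,
$$\PP\big(q_1,\dots,q_k\text{ have angle}\geq\theta,\ |q_1-q_k|\leq t\big)\leq\Big(\frac{k}{S\theta}\Big)^{C\log k}\,t^m .$$
\end{proposition}

\begin{proof}
Let $c(k,\theta)\geq1$ be the least constant such that the left side is at most $c(k,\theta)t^m$ for all $t\geq\rho$ and all lengths up to $k$. Write $W$ for quantities of the form $(k/(S\theta))^C$. These absorb $\Lambda$, sums over scales and indices, and negative powers of $s_*=s_{\theta/2}$. Consecutive bounces are $\theta/C$ apart, so $c(2,\theta)\leq W$. It suffices to prove that
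\begin{equation}\label{recursion}
c(k,\theta)\leq Wc',\qquad c'=c(k',\theta/4),
\end{equation}
where $k'=k-1$ if $k\leq40$, and $k'=\lfloor3k/4\rfloor$ otherwise. We may assume that $s_*\geq\rho$, since otherwise \eqref{recursion} is trivial.

Let $s(i)$ be the largest scale $s\leq s_*$ for which $q_i$ is $s$-free among $q_1,\dots,q_k$. If $s(i)<s_*$, then another bounce lies within $20s(i)$ of $q_i$.

Let $F(t)$ be the event that all $k$ angles are at least $\theta/2$ and that, for some $a\neq k-1$ and $b\neq2$,
$$|q_1-q_k|\leq t,\qquad|q_a-q_{k-1}|\leq t,\qquad|q_2-q_b|\leq t .$$
We claim that
\begin{equation}\label{three}
\PP(F(t))\leq Wc't^m\qquad\text{for all }t\geq\rho .
\end{equation}

Let us first deduce \eqref{recursion}. Split the event in the statement according to the value of $s=\max\{s(2),s(k-1)\}$. By time reversal we may assume that $s=s(k-1)$. If $s=s_*$, Lemma~\ref{resample}(a) with $i=k-1$ gives the bound $Wt^m$. If $s<s_*$ and $s\leq t$, then $F(20t)$ occurs. If $t<s<s_*$, the same lemma gives the bound $\Lambda(t/s)^m\PP(F(\Lambda s))\leq Wc't^m$.

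It remains to prove \eqref{three}. We may assume that $t$ is much smaller than $\theta$, so that $a\leq k-2$. If $k\leq40$, or $a\geq k/4+1$, or $b\leq3k/4$, then two bounces of a subpath with at most $k'$ bounces are $t$-close. Stationarity then gives \eqref{three}.

So fix $a<k/4+1$ and $b>3k/4$. Let $I$ be $\lfloor k/2\rfloor$ or $\lceil k/2\rceil$, and put $\sigma=\min\{s(I),s(I+1)\}$. If $\sigma<s_*$, some $q_j$ with $j\notin\{I,I+1\}$ is within $20\sigma$ of $q_I$ or $q_{I+1}$. The conditions on $a$ and $b$ are exchanged by time reversal, so we may assume that $j<I$. The subpath from $q_j$ to $q_{I+1}$ has at most $k'$ bounces. This settles the case $\sigma\leq t$, $\sigma<s_*$.

In the remaining cases, observe that the line $x_{k-1}$ passes within $Ct$ of the two points $q_a$ and $q_1$. These points are at least $\theta/C$ apart, and they belong to the data retained for $i=I$. So $x_{k-1}$ lies in a set of measure at most $\Lambda t^{2m}$ determined by the retained data. Apply Lemma~\ref{resample}(b) with $i=I$ and both scales equal to $\sigma$. If $\sigma=s_*$, we obtain the bound $Wt^{2m}$. If $t<\sigma<s_*$, we take for $E^+$ the event that the first $I+1$ angles are at least $\theta/4$ and that $q_j$ is within $\Lambda\sigma$ of $q_I$ or $q_{I+1}$. We obtain the bound
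$$\Lambda\,(t/\sigma)^{2m}\,c'(\Lambda\sigma)^m\leq Wc't^m .$$
Summing over $a,b,j$ and $\sigma$ proves \eqref{three}.
\end{proof}

In particular, for $k\leq J^C$ and $\theta\geq J^{-C}$, the bound in Proposition~\ref{collision} is $Lt^m$.

\section{Close orbits \emph{versus} spreading}\label{s:spread}

In this section all angles are at least $1/(CJ)$, so that $\Lambda=J^C$.

\subsection{Pairs of orbits separate}

Fix a scale $\sigma>\rho$, and fix the parameters of the bumps of scale larger than $\sigma$. The \emph{renewed process} moves a pair of lines as follows. At each step we draw new parameters for all bumps of scale in $(\rho,\sigma]$, common to the two lines, and we draw an independent kick for each line. Put
$$D_\sigma=\{(x,y):x\in K_{1/J},\ d(x,y)\leq\sigma\}.$$

\begin{lemma}\label{escape}
There is a constant $C_1$, independent of $\sigma$ and of the fixed parameters, with the following property. Let $N=J^{C_1}$ and start the renewed process from $\mu\times\mu$. Then the event that it lies in $D_\sigma$ at all times $0,\dots,N-4$ has measure at most $\rho^{4m}$.
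\end{lemma}

\begin{proof}
Let $g$ be the random map given by three steps. It preserves $\mu\times\mu$. Let $F\in L^2(X\times X)$ be supported in $D_\sigma$, and put
$$\mathcal E=\|F\|^2-\|\EE\, F\circ g\|^2=\int\Var\big(F(gz)\big)\,dz .$$
We show that $\|F\|^2\leq\Lambda\mathcal E$. This says that $F\mapsto\one_{D_\sigma}\EE\,F\circ g$ has norm at most $1-1/\Lambda$ on $L^2(D_\sigma)$, and the lemma follows.

For $z=(x,y)$, write $\bar d(z)=d(x,y)+\rho$ and
$$e(z)=\avg_{y'\in B(y,\bar d(z)/\Lambda)}|F(x,y)-F(x,y')|^2 .$$
The main point is that, with a suitable $\Lambda$ in this definition,
\begin{equation}\label{local}
\int_{D_{2\sigma}}e\leq\Lambda\mathcal E .
\end{equation}

Fix a scale $s\leq\sigma$. Given either end of the three steps, and given the parameters of all other scales, the six bounces are determined up to $\Lambda s$. So at most $\Lambda$ bumps of scale $s$ are relevant. The variance of $F(gz)$ is at least the mean variance obtained by resampling any two relevant bumps. We average this inequality over the scales and the relevant pairs, and change variables from $z$ to $gz$. This gives
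\begin{equation}\label{variance}
\Lambda\mathcal E\geq\int\EE\sum_{s}\sum_{\beta,\beta'}\big|F(z)-F(g_{\beta\beta'}g^{-1}z)\big|^2\,dz ,
\end{equation}
where $g_{\beta\beta'}$ is $g$ with the parameters of $\beta$ and $\beta'$ resampled.

Now fix the end point $z=(x,y)\in D_{2\sigma}$. We claim that there is a scale $s\geq\bar d(z)/\Lambda$ such that the following holds with probability at least $1/2$. At two consecutive steps, the bounces of the second line are within $s$ of the centers of bumps $\beta,\beta'$ of scale $s$. These bumps do not affect the first line, and their parameters are at distance at least $s/\Lambda$ from the boundary of their balls.

If $d(x,y)\leq\Lambda\rho$, take $s=\rho$ and use the kicks of the second line. Otherwise let $w_1,w_2,w_3$ be the distances between the bounces of the two lines at the three steps. A chord is determined by its endpoints, so $\max\{w_2,w_3\}\geq d(x,y)/\Lambda$. Suppose that $w_j\geq d(x,y)/\Lambda$, with $j\in\{2,3\}$. Then a renewed bump of scale comparable to $d(x,y)/\Lambda$ acts at step $j$ on the second line only. Apply Lemma~\ref{bumps}(a) to it, backwards in time. If $\Lambda'$ is a large enough power of $J$, the event that $w_j\geq d(x,y)/\Lambda$ and $w_{j-1}\leq d(x,y)/\Lambda'$ has probability at most $1/8$. So, with probability at least $3/4$, two consecutive $w_j$ exceed $d(x,y)/\Lambda'$. Take $s$ comparable to $d(x,y)/(20\Lambda')$. In both cases, the probability that some relevant parameter is within $s/\Lambda$ of the boundary of its ball is at most $1/4$, for $\Lambda$ large. This proves the claim.

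On the event in the claim, resampling $\beta$ and $\beta'$ by small amounts leaves $x$ unchanged. By Lemma~\ref{bumps}(b), the law of the new second line dominates $1/\Lambda$ times the uniform law on $B(y,\bar d(z)/\Lambda)$. So \eqref{variance} implies \eqref{local}.

Finally, fix $x$ and use a chart centered at $x$. Consider the map
$$\Phi(y)=y+\delta\,(|y|+\rho)\,\frac{y}{|y|},\qquad\delta=1/\Lambda .$$
It is injective and its Jacobian is at least $1$. For $\delta$ small enough, the balls which define $e(x,y)$ and $e(x,\Phi y)$ overlap in a fixed proportion. Hence
$$|F(x,y)-F(x,\Phi y)|^2\leq C\big(e(x,y)+e(x,\Phi y)\big).$$
After at most $CJ/\delta$ iterations of $\Phi$ the pair has left $D_\sigma$, where $F$ is supported. Summing along the iterates and integrating, we get $\|F\|^2\leq\Lambda\int_{D_{2\sigma}}e$.
\end{proof}

\subsection{A Hilbert--Schmidt estimate}

Put $r=\eta^{3/m}$. A finite path is \emph{good} if its lines lie in $K_{1/J}$ and its bounces are pairwise at least $r$ apart. For fixed $\psi$, define a contraction $Q$ of $L^2(X)$ by
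$$Qu(x)=\EE_\psi\big[\one_{\{x_0,\dots,x_{N+4}\text{ is good}\}}\,u(x_{N+4})\mid x_0=x\big].$$

\begin{proposition}\label{hs}
We have $\EE\,\|Q\|_{\HS}^2\leq L\eta^{-3}$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{bumps}(b) to the kicks. The transition kernel of two steps in $K_{1/J}$ has density at most $\Lambda\rho^{-2m}$, and it is supported within $\Lambda\rho$ of the graph of $T_\psi^2$. We use this for the first two and the last two steps, and expand the square of the kernel of $Q$. We find
$$\EE\,\|Q\|_{\HS}^2\leq\Lambda\rho^{-4m}\,\PP(E),$$
where $E$ is the event that two paths $x_0,\dots,x_N$ and $y_0,\dots,y_N$ are good and satisfy $d(x_0,y_0)\leq\Lambda\rho$ and $d(x_N,y_N)\leq\Lambda\rho$.

Let $\sigma\in[r/2,S]$ be the largest scale such that, within each path, the bounces are pairwise at least $\sigma$ apart. We split $E$ according to $\sigma$. By symmetry we may assume that either $\sigma=S$ or two bounces of the path $x$ are $2\sigma$-close. Let $E_0$ be the event that this alternative holds, that the path $x$ lies in $K_{1/J}$, and that $d(x_0,y_0)\leq\Lambda\rho$. By Proposition~\ref{collision}, and since $S^{-m}\leq L$,
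\begin{equation}\label{cost}
\PP(E_0)\leq L\rho^{2m}\sigma^m .
\end{equation}
Let $\sigma'$ be a scale comparable to $\sigma/\Lambda$, with $\Lambda$ large. There are two cases.

\emph{Case 1: $d(x_i,y_i)\leq\sigma'$ for all $i\leq N-4$.} Reveal the bumps of scale at most $\sigma'$ step by step, as the two paths come near them. Those revealed at a given step lie within $\sigma/4$ of the current bounce of $x$. So no bump is revealed at two different steps, and the two paths can be coupled with the renewed process for as long as this remains true. By Lemma~\ref{escape}, this case has measure at most $\rho^{4m}$.

\emph{Case 2: there is a first $i\leq N-4$ with $d(x_i,y_i)>\sigma'$.} Let $w_j$ be the distance between the $j$-th bounces of the two paths. For $i\leq j\leq i+3$ we have $w_j\leq\sigma/10$. So the $j$-th bounce of $y$ is at least $\sigma/2$ away from every bounce of either path with a different index. Moreover, of any two consecutive numbers among $w_i,\dots,w_{i+3}$, one is at least $\sigma/\Lambda$. Choose $k\in\{i,i+1\}$ with $w_k\geq\sigma/\Lambda$. We apply Lemma~\ref{resample} to the path $y$, retaining all of $x$, with $B=B(x_N,\Lambda\rho)$.

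If $w_{k+1}\geq\sigma/\Lambda$, part (b) at the bounces $k,k+1$, with equal scales, gives the bound $\Lambda(\rho/\sigma)^{2m}\PP(E_0)$.

Otherwise $w_{k+2}\geq\sigma/\Lambda$. Let $s$ be the largest scale for which the bounce $k+1$ of $y$ is $s$-free, so that $w_{k+1}\leq20s$. Part (b) at the bounces $k+1,k+2$, with scales $s\leq s'$ and $s'\geq\sigma/\Lambda$, gives the factor $\Lambda\rho^{2m}(s\sigma)^{-m}$. In the event $E^+$ we keep $E_0$, the angles and the freeness at the bounce $k$, and the inequality $w_{k+1}\leq\Lambda s$. We now stop $y$ at the bounce $k+1$ and apply part (a) at the bounce $k$, which gives the factor $\Lambda(s/\sigma)^m$. The result is again $\Lambda(\rho/\sigma)^{2m}\PP(E_0)$.

Using \eqref{cost} and summing over indices and scales, we obtain $\PP(E)\leq L\rho^{4m}r^{-m}=L\rho^{4m}\eta^{-3}$.
\end{proof}

\section{Almost invariant sets \emph{versus} random walls}\label{s:sets}

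Put $N_1=J(N+4)$. Given $\psi$, a family of sets $A_i\subset X$, $|i|\leq N_1+2$, is \emph{coherent} if
$$\PP_\psi\big(\one_{A_i}(x_i)\neq\one_{A_j}(x_j)\big)\leq\eta^3\qquad\text{for all }i,j .$$
We call $\one_{A_i}(x_i)$ the \emph{label} at time $i$. A coherent family may depend on $\psi$ in an arbitrary way. Our aim is to show that, for most $\psi$, all coherent families are almost trivial.

\subsection{Labels survive the resampling of a bump}

Fix $\theta_1>0$, and let $\ell\in\{\eta^2,\eta^3\}$. For a bump $\beta$ of scale $\ell$, let $U_\beta$ be the set of lines in $K_{\theta_1}$ whose exit point is within $2\ell$ of the center of $\beta$. Here the exit point is taken on the table obtained from $\Gamma_\psi$ by deleting all bumps of scale $\ell$. Let $T_{\beta,v}$ be the map $T_{\psi+\kappa}$ with the parameter of $\beta$ replaced by $v$. For $i\in\{-1,0\}$, put
$$\Phi_\beta(v)=\int_{U_\beta}\EE_\kappa\big|\one_{A_{i-1}}(x)-\one_{A_i}(T_{\beta,v}x)\big|\,d\mu(x).$$

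\begin{proposition}\label{test}
With probability tending to $1$, the function $\psi$ has the following property. For every coherent family, and for both values of $\ell$ and of $i$,
$$\sum_\beta\EE_v\min\{\Phi_\beta(v),\eta^6\}\leq L\eta^3 .$$
\end{proposition}

\begin{proof}
We take $i=0$, the other case being identical. By Lemma~\ref{angles}, Propositions~\ref{collision} and~\ref{hs}, and Markov's inequality, with probability tending to $1$ we have
\begin{equation}\label{typical}
\|Q\|_{\HS}^2\leq L\eta^{-3},\qquad
\PP_\psi\big(x_0\in K_{\theta_1/C},\ (x_j)_{|j|\leq N_1+2}\text{ is not good}\big)\leq L\eta^3 .
\end{equation}

\emph{Step 1: there are few candidates.} Choose a random set $\cC$ of bumps of scale $\ell$, including each one independently with probability $p=c/N_1$, where $c$ is a small constant. This set is only a device for the proof. Call $\beta\in\cC$ \emph{active} if no other bump of $\cC$ has its center within $30\ell$ of that of $\beta$.

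Define $Q_\cC$ like $Q$, but discard also the paths which have a bounce within $5\ell$ of a center of $\cC$. This operator does not depend on the parameters of the bumps in $\cC$, and $\|Q_\cC\|_{\HS}\leq\|Q\|_{\HS}$.

Suppose that $\|Q_\cC\|^2_{\HS}\leq L\eta^{-3}$. Then $Q_\cC=Q_0+Q_1$, where $Q_0$ has rank at most $4L\eta^{-3}$ and $\|Q_1\|\leq1/2$. The operator $Q_\cC^J-Q_1^J$ has rank at most $J$ times that of $Q_0$, and $\|Q_1^J\|\leq\rho$. Hence the set
$$\{Q_\cC^Ju:0\leq u\leq1\}\cup\{(Q_\cC^*)^Ju:0\leq u\leq1\}$$
contains a subset $\mathcal N$ which is $\eta^3$-dense in it for the $L^1$ norm and has at most $\exp(L\eta^{-3})$ elements. We choose $\mathcal N$ independently of the parameters in $\cC$.

\emph{Step 2: all candidates are tested at once.} For a coherent family, write $A^1_j=A_j$ and $A^0_j=X\setminus A_j$, and put
$$f^a=Q_\cC^J\one_{A^a_{N_1}},\qquad b^a=(Q_\cC^*)^J\one_{A^a_{-1-N_1}}\qquad(a=0,1).$$
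For an active bump $\beta$, define
$$D_\beta(v)=\int_{U_\beta}\EE_\kappa\big[b^1(x)f^0(T_{\beta,v}x)+b^0(x)f^1(T_{\beta,v}x)\big]\,d\mu(x).$$
The sets $U_\beta$ of the active bumps are disjoint. Let $v_\beta$ be the actual parameter of $\beta$. By the Markov property, $\sum_\beta D_\beta(v_\beta)$ is at most the measure of the paths whose labels at times $-1-N_1$ and $N_1$ differ. So this sum is at most $\eta^3$.

Fix $\cC$ and all parameters outside $\cC$, and replace the four functions $f^a,b^a$ by fixed elements of $\mathcal N$. Then the variables $Y_\beta=\min\{D_\beta(v_\beta),\eta^6\}$, for $\beta$ active, are independent. They satisfy $\EE\exp(-Y_\beta/\eta^6)\leq\exp(-\EE Y_\beta/(2\eta^6))$. Therefore
$$\operatorname{Prob}\Big(\sum Y_\beta\leq\frac12\sum\EE Y_\beta-t\Big)\leq\exp(-t/\eta^6).$$
For $t=L\eta^3$, with $L$ large, we can sum this bound over all quadruples in $\mathcal N$. Passing from the four functions to their approximations changes the sums by at most $C\eta^3$, because billiard maps preserve $\mu$. So, outside an event of probability $\exp(-\eta^{-3})$, the bound on $\|Q_\cC\|_{\HS}$ implies that every coherent family satisfies
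\begin{equation}\label{tested}
\sum_{\beta\text{ active}}\EE_v\min\{D_\beta(v),\eta^6\}\leq L\eta^3 .
\end{equation}
The left side is always at most $C$. By Fubini's theorem, for $\psi$ in a set of probability tending to $1$, the bound \eqref{tested} holds on average over $\cC$, for every coherent family.

\emph{Step 3: comparison of $D_\beta$ with $\Phi_\beta$.} Call a line $y\in K_{\theta_1/C}$ \emph{forward regular} if the following holds with probability at least $3/4$. The path of length $N_1$ starting at $x_0=y$ is good, its bounces are at least $r/2$ away from the entry point of $y$, and its label at time $N_1$ is $\one_{A_0}(y)$. Define \emph{backward regular} lines $x=x_{-1}$ symmetrically. By \eqref{typical} and coherence, the irregular lines have measure at most $L\eta^3$.

Let $\Phi'_\beta(v)$ be the part of the integral $\Phi_\beta(v)$ where $x$ is backward regular and $y=T_{\beta,v}x$ is forward regular. Then
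\begin{equation}\label{irregular}
\sum_\beta\EE_v\big(\Phi_\beta(v)-\Phi_\beta'(v)\big)\leq L\eta^3 .
\end{equation}

Condition on $\beta$ being active, which has probability at least $p/2$. Since $m\geq2$, we have $r\geq\eta^{3/2}$, which is much larger than $\ell$. So the paths in the definition of regularity stay at least $40\ell$ away from the center of $\beta$. Each of them avoids the $5\ell$-neighborhoods of the centers of $\cC$ with conditional probability at least $1-CN_1p$.

Consider a pair $(x,y)$ which contributes to $\Phi'_\beta(v)$, and let $a=\one_{A_{-1}}(x)$, so that $\one_{A_0}(y)=1-a$. If $c$ is small, then $b^a(x)$ and $f^{1-a}(y)$ both have conditional mean at least $2/3$. They take values in $[0,1]$, so their product has conditional mean at least $1/3$.

Let $D'$ be the integral of this product over the pairs which contribute to $\Phi'=\Phi'_\beta(v)$. We have $D'\leq D_\beta(v)$ and $D'\leq\Phi'$, and the conditional mean of $D'$ is at least $\Phi'/3$. Since $\min\{D',\eta^6\}\geq(D'/\Phi')\min\{\Phi',\eta^6\}$, it follows that
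$$\EE_\cC\big[\one_{\{\beta\text{ active}\}}\min\{D_\beta(v),\eta^6\}\big]\geq\frac p6\min\{\Phi'_\beta(v),\eta^6\}.$$
The proposition now follows from \eqref{tested} and \eqref{irregular}.
\end{proof}

\subsection{Coherent families are almost trivial}

\begin{proposition}\label{trivial}
Fix $\varepsilon>0$. With probability tending to $1$, the function $\psi$ is such that every coherent family satisfies $\min\{\mu(A_0),\mu(X\setminus A_0)\}\leq\varepsilon$.
\end{proposition}

\begin{proof}
Write $A=A_0$. Choose a small $c_0>0$ such that, for large $J$, the chords of $\Gamma_\psi$ of length at least $c_0$ fill $X$ up to measure $\varepsilon/2$. These chords have angle at least some fixed $\theta_0$. All the lines considered below have angle at least $\theta_0/C$, and all integrals are taken over such sets of lines. We apply Proposition~\ref{test} with a sufficiently small fixed $\theta_1$.

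\emph{Step 1: $A$ is regular at the scale $\ell=\eta^3$.} Here $\Phi_\beta\leq\mu(U_\beta)\leq C\eta^{3m}\leq C\eta^6$. So Proposition~\ref{test} gives $\sum_\beta\EE_v\Phi_\beta(v)\leq L\eta^3$ for $i=-1$ and for $i=0$.

Given a line $y$, choose bumps $\beta_1,\beta_2$ of scale $\ell$ whose centers are within $\ell$ of the two bounces which precede $y$ in $\Gamma_\psi$. Fix the two kicks, and put $x=(T_{\beta_2,0}T_{\beta_1,0})^{-1}y$. Changing the parameters moves the bounces by at most $C\alpha\ell$. Hence $x\in U_{\beta_1}$, and $T_{\beta_1,v_1}x\in U_{\beta_2}$ for all $v_1$. By Lemma~\ref{bumps}(b), the law of $T_{\beta_2,v_2}T_{\beta_1,v_1}x$ dominates $1/\Lambda$ times the uniform law on $B(y,\delta)$, where $\delta=\eta^3/\Lambda$. So the oscillation
$$o(y)=\avg_{y',y''\in B(y,\delta)}|\one_A(y')-\one_A(y'')|$$
is at most $\Lambda$ times the probability that one of these two steps changes the label. We integrate over $y$ and the kicks. The maps preserve $\mu$, and each line is associated with boundedly many pairs of bumps. Therefore $\int o\leq L\eta^3$.

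Let $u(y)$ be the average of $\one_A$ on $B(y,\delta/2)$. Then
\begin{equation}\label{smooth}
\int|u-\one_A|\leq L\eta^3,\qquad|u(y)-u(y')|\leq C\,o(y)\quad\text{if }d(y,y')\leq\delta/2 .
\end{equation}

\emph{Step 2: the label hardly depends on the direction.} Now take $\ell=\eta^2$ and $i=0$. There are about $\ell^{-m}$ bumps of this scale, and $\ell^{m+1}\leq\eta^6$. By Proposition~\ref{test}, the average of $\min\{\Phi_\beta(v)/\ell^{m+1},1\}$ over $\beta$ and $v$ is at most $L\eta$. Put
$$G_\beta=\{v:\Phi_\beta(v)\leq\eta^{1/4}\ell^{m+1}\}.$$
By Markov's inequality, $G_\beta$ has probability at least $1-\eta^{1/4}$ for all but a proportion $L\eta^{1/2}$ of the bumps. We discard the exceptional bumps, and the points of $\Gamma$ whose nearest center belongs to one of them.

Write a line as $y=(q,w)$, where $q$ is its entry point on $\Gamma_\psi$ and $w$ is its direction. Let $\beta$ be the bump whose center is nearest to $q$. Put
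$$g(y)=\one_{A_{-1}}(T_\psi^{-1}y),\qquad y_v=T_{\beta,v}T_\psi^{-1}y ,$$
and let $w_v$ be the direction of $y_v$. Changing the parameter changes the height of the table by at most $C\ell^2$. So $y_v$ is within $C\ell^2=C\eta^4\leq\delta/2$ of the line $(q,w_v)$. Define
$$e(q,w)=\EE_\kappa\EE_v\big[\one_{G_\beta}(v)\,|g(q,w)-u(q,w_v)|\big].$$
By \eqref{smooth}, we may replace $u(q,w_v)$ by $\one_A(y_v)$ at a total cost of $L\eta^3$. The definition of $G_\beta$ then gives
$$\int e\leq C\eta^{1/4}\ell+L\eta^3\leq C\eta^{1/4}\ell .$$

Let $|w-w'|\leq\ell/\Lambda$, with $\Lambda$ large, and fix the kick. By Lemma~\ref{bumps}(a), the laws of $w_v$ and $w'_v$ both dominate $1/\Lambda$ times the uniform law on a common ball. The parameters outside $G_\beta$ account for a proportion at most $\Lambda\eta^{1/4}$ of that ball. Comparing both values of $g$ with $u(q,\cdot)$ on the rest of the ball, we get
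$$|g(q,w)-g(q,w')|\leq\Lambda\big(e(q,w)+e(q,w')\big).$$

The inward directions at $q$ of angle at least $\theta_0$ form a convex spherical cap. Join two directions of the cap by a geodesic, cut it into $\Lambda/\ell$ equal pieces, and average the last inequality. Including the discarded points $q$, we obtain
$$\iiint|g(q,w)-g(q,w')|\,dq\,dw\,dw'\leq\frac\Lambda\ell\int e+L\eta^{1/2}\leq L\eta^{1/4}.$$
Finally, $T_{\psi+\kappa}T_\psi^{-1}y$ is within $C\rho$ of $y$. So coherence and \eqref{smooth} give $\int|g-\one_A|\leq L\eta^3$. We conclude that $\one_A$ is within $L\eta^{1/4}$, in $L^1$, of a function $h(q)$ of the entry point.

\emph{Step 3: conclusion.} Reversing time and the orientation of the lines turns a coherent family into a coherent family. So $\one_A$ is also within $L\eta^{1/4}$ of a function $h'(q')$ of the exit point. Thus
$$\iint_{|q-q'|\geq 2c_0/3}|h(q)-h'(q')|\,dq\,dq'\leq L\eta^{1/4},$$
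provided that $\theta_0$ was chosen small enough. For any two points of $\Gamma$, the points $q'$ at distance at least $c_0$ from both form a set whose measure is bounded below. Hence $h$ is within $L\eta^{1/4}$ of a constant. The same is then true of $\one_A$ on the chords of length at least $c_0$, and the proposition follows.
\end{proof}

\section{Weak mixing (proof of Theorems~\ref{main} and~\ref{dense})}\label{s:final}

\subsection{Proof of Theorem~\ref{dense}}

Put $H=H_J=\eta^{-8}$. Subtracting a constant from $\varphi'$, we may assume that $\int_X\varphi'\,d\mu=0$.

\begin{lemma}\label{decay}
We have $\|P^H\varphi'\|_{L^2(X)}\to0$ in probability.
\end{lemma}

\begin{proof}
Put $u_j=P^j\varphi'$ and $N_2=N_1+2$. The norms $\|u_j\|$ decrease. So there is $j\in[N_2,H-N_2]$ such that
$$\|u_{j-N_2}\|^2-\|u_{j+N_2}\|^2\leq CN_2/H .$$
The process $u_{j-i}(x_i)$, $|i|\leq N_2$, is a martingale, and the left side is the second moment of its total increment. Hence the integral of $\max_i u_{j-i}(x_i)-\min_i u_{j-i}(x_i)$ is at most $L\eta^4$.

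For a real number $a$, consider the sets $A_i(a)=\{u_{j-i}>a\}$. The last integral equals the integral over $a$ of the measure of the paths whose labels are not all equal. So the family $(A_i(a))$ is coherent for all $a$ outside a set of measure $L\eta$. By Proposition~\ref{trivial}, with probability tending to $1$,
$$\iint|u_j(x)-u_j(y)|\,d\mu\,d\mu=2\int\mu(A_0(a))\,\mu(X\setminus A_0(a))\,da\leq C\varepsilon+L\eta .$$
The function $u_j$ is uniformly bounded and has mean zero, $\|u_H\|\leq\|u_j\|$, and $\varepsilon$ is arbitrary. The lemma follows.
\end{proof}

It remains to replace the renewed kicks by a single one. Consider two independent paths of length $H$, and put $\theta=1/H$. We discard three events.
\begin{enumerate}
\item Some line misses the table or has a bounce of angle less than $\theta$. A bounce of angle at least $\theta$ is always followed by another bounce. By stationarity, this event has measure at most $o(1)+CH\theta^2=o(1)$.
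\item All angles are at least $\theta$, and two bounces of the same path are $20\rho$-close. Since $\log H\leq CJ^{1/3}$, Proposition~\ref{collision} bounds the measure of this event by $H^2\exp(CJ^{2/3})\rho^m=o(1)$.
\item A bounce of one path is $20\rho$-close to a bounce of the other. The initial lines are independent, so this event has measure at most $CH^2\rho^m=o(1)$.
\end{enumerate}

Now follow two orbits of the fixed map $T_{\psi+\kappa}$, revealing each bump of $\kappa$ when an orbit first bounces within $5\rho$ of its center. Until a bump is needed for the second time, the two orbits have the same law as two paths. Outside the three events above, this never happens. The two laws therefore differ by $o(1)$ in total variation, and
$$\EE\Big(\int_X\varphi\,(\varphi'\circ T_{\psi+\kappa}^H)\,d\mu\Big)^2=\EE\,\langle\varphi,P^H\varphi'\rangle^2+o(1).$$
The right side tends to zero by Lemma~\ref{decay}. The measures $\mu|_X$ and $\mu_{\Gamma^J}$ also differ by $o(1)$ in total variation. This proves Theorem~\ref{dense}. \qed

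\subsection{Proof of Theorem~\ref{main}}

Let $(\varphi_i)$ be a sequence of continuous functions on $\mathcal L$ which is dense for uniform convergence on compact sets. For $k\geq1$, put
$$\mathcal O_k=\big\{\Gamma\in\mathcal T:\text{ for some }H\geq k,\ |\operatorname{Cor}^H_\Gamma(\varphi_i,\varphi_j)|<1/k\text{ for all }i,j\leq k\big\}.$$
Each correlation depends continuously on $\Gamma$, so $\mathcal O_k$ is open. Smooth tables are dense, so $\mathcal O_k$ is dense by Theorem~\ref{dense}.

Let $\Gamma\in\bigcap_k\mathcal O_k$. Then there is a sequence of times along which the correlations of all pairs $\varphi_i,\varphi_j$ tend to zero. By density, the same holds for all pairs of functions in $L^2(\mu_\Gamma)$. If $\varphi$ is an eigenfunction of $T_\Gamma$ with mean zero, then $|\langle\varphi,\varphi\circ T_\Gamma^H\rangle|=\|\varphi\|^2$ for every $H$, and so $\varphi=0$. Hence $T_\Gamma$ is weakly mixing. \qed

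\begin{thebibliography}{99}

\bibitem{ACW1} A. Avila, S. Crovisier and A. Wilkinson, \emph{Diffeomorphisms with positive metric entropy}, Publ. Math. IH\'ES 124 (2016).

\bibitem{ACW2} A. Avila, S. Crovisier and A. Wilkinson, \emph{Symplectomorphisms with positive metric entropy}, Proc. London Math. Soc. (2022); arXiv:1904.01045.

\bibitem{BS} P. Baxendale and D. Stroock, \emph{Large deviations and stochastic flows of diffeomorphisms}, Probab. Theory Related Fields 80 (1988).

\bibitem{BDLGT} M. Bessa, G. Del Magno, J. Lopes Dias, J. P. Gaiv\~ao and M. J. Torres, \emph{Billiards in generic convex bodies have positive topological entropy}, Adv. Math. 442 (2024).

\bibitem{BRT} M. Bessa, J. Rocha and M. J. Torres, \emph{Shades of hyperbolicity for Hamiltonians}, Nonlinearity 26 (2013); arXiv:1212.4874.

\bibitem{Bo} J. Bochi, \emph{$C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents}, J. Inst. Math. Jussieu 9 (2010).

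\bibitem{Bu} L. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. 65 (1979).

\bibitem{BR} L. Bunimovich and J. Rehacek, \emph{How high-dimensional stadia look like}, Comm. Math. Phys. 197 (1998).

\bibitem{CT} A. Clarke and D. Turaev, \emph{Arnold diffusion in multidimensional convex billiards}, Duke Math. J. 172 (2023).

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).

\bibitem{Gr} P. Gruber, \emph{Convex billiards}, Geom. Dedicata 33 (1990).

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

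\bibitem{KP} V. Kovachev and G. Popov, \emph{Invariant tori for the billiard ball map}, Trans. Amer. Math. Soc. 317 (1990).

\bibitem{La} V. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973).

\bibitem{Me} R. Melrose, \emph{Equivalence of glancing hypersurfaces}, Invent. Math. 37 (1976).

\bibitem{OU} J. Oxtoby and S. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941).

\bibitem{PS} V. Petkov and L. Stoyanov, \emph{Geometry of Reflecting Rays and Inverse Spectral Problems}, Wiley, 1992.

\bibitem{Ta} S. Tabachnikov, \emph{Billiards}, Panoramas et Synth\`eses 1, Soc. Math. France, 1995.

\end{thebibliography}

\end{document}
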